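\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Td}{Td}

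\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Isotropic subvarieties and the period-index problem]{Isotropic subvarieties and the period-index problem for hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a polarized hyperk\"ahler fourfold of type $K3^{[2]}$. We prove that $\ind(\alpha)$ divides $C\cdot\per(\alpha)^2$ for every Brauer class $\alpha$ on $X$, where $C$ depends only on the degree of the polarization. This is Huybrechts' period-index conjecture up to a constant, with no prime excluded, and the exponent is optimal. For varieties of type $K3^{[n]}$ we obtain the exponent $2n-2$. We obtain the optimal exponent $n$ provided that these varieties contain Lagrangian subvarieties, as Voisin has conjectured. The twisted sheaves are constructed by restricting Markman's projectively hyperholomorphic bundles to isotropic subvarieties.
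\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $X$ be a smooth complex projective variety and let $\alpha\in\Br(X)$. The \emph{period} $\per(\alpha)$ is the order of $\alpha$. The \emph{index} $\ind(\alpha)$ is the degree of the division algebra over $\CC(X)$ which represents $\alpha$. The period divides the index, and the two have the same prime factors. The period-index problem asks for a bound in the opposite direction. The classical question, see~\cite{ct}, is whether
\begin{equation}\label{classical}
\ind(\alpha)\mid\per(\alpha)^{\dim X-1}.
\end{equation}
For surfaces the answer is positive, by a theorem of de Jong~\cite{dejong}.

Huybrechts~\cite{huy} conjectured that on a hyperk\"ahler (HK) variety of dimension $2n$ one has the much stronger bound
\begin{equation}\label{hkbound}
\ind(\alpha)\mid\per(\alpha)^{n}.
\end{equation}
He gave evidence for it from Lagrangian fibrations and from Hilbert schemes of $K3$ surfaces. Varieties of type $K3^{[n]}$ were then studied by Hotchkiss, Maulik, Shen, Yin and Zhang~\cite{hmsyz}, by means of the projectively hyperholomorphic bundles of Markman~\cite{mar-isom}. They obtained the exponent $2n$, and the exponent $n$ for large sets of classes when the Picard number is at least $2$. Bottini and Huybrechts~\cite{bh} proved~\eqref{hkbound} for the so-called non-special classes, in any Picard number, and showed that the exponent $n$ cannot be lowered.

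These results on varieties of type $K3^{[n]}$ assume that $\per(\alpha)$ is prime to an integer which depends on $X$. Each prime that is left out accounts for infinitely many Brauer classes, of unbounded period. It is therefore natural to ask how fast the index grows with the period on the \emph{whole} Brauer group. We settle this question for fourfolds of type $K3^{[2]}$. In higher dimension we get below the exponent in~\eqref{classical}, and we show that the optimal exponent follows from a well-known conjecture on subvarieties of HK varieties.

\subsection{Main results}
Throughout the paper $n\ge2$, polarizations are primitive, and $q_X$ is the Beauville--Bogomolov--Fujiki form of $X$.

\begin{thm}\label{thm:main}
Let $n\ge 2$ and $d\ge1$. There exists a positive integer $C=C(n,d)$ such that
\begin{equation}
\ind(\alpha)\mid C\cdot\per(\alpha)^{2n-2}
\end{equation}
for every polarized HK variety $(X,h)$ of type $K3^{[n]}$ with $q_X(h)=2d$ and every $\alpha\in\Br(X)$. In particular, on fourfolds of type $K3^{[2]}$ we have
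\begin{equation}\label{fourfolds}
\ind(\alpha)\mid C\cdot\per(\alpha)^{2}.
\end{equation}
\end{thm}

The exponent in~\eqref{fourfolds} is optimal for every $d$, see Subsection~\ref{subsec:lower}. If $\per(\alpha)=p^k$ and $k\ge\ord_p(C)$, then Theorem~\ref{thm:main} gives~\eqref{classical}. Since $\Br(X)[C]$ is finite, we get the following.

\begin{crl}
On a projective HK variety of type $K3^{[n]}$, the bound~\eqref{classical} holds for all but finitely many Brauer classes of prime power period.
\end{crl}

Theorem~\ref{thm:main} is a special case of a result which trades subvarieties for exponents. An irreducible subvariety of a HK variety is \emph{isotropic} if the symplectic form pulls back to zero on a desingularization.

\begin{dfn}\label{dfn:inj}
Let $1\le j\le n$. We say that $\mathrm{I}(n,j)$ holds if there exists $d_0$ with the following property. Every polarized HK variety $(Y,h_Y)$ of type $K3^{[n]}$ with Picard number $1$ and $q_Y(h_Y)\ge d_0$ contains an isotropic subvariety of dimension $j$.
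\end{dfn}

\begin{thm}\label{thm:isotropic}
Suppose that $\mathrm{I}(n,j)$ holds, and let $d\ge1$. There exists a positive integer $C$ such that
\begin{equation}\label{jbound}
\ind(\alpha)\mid C\cdot\per(\alpha)^{2n-j}
\end{equation}
for every polarized HK variety $(X,h)$ of type $K3^{[n]}$ with $q_X(h)=2d$ and every $\alpha\in\Br(X)$.
\end{thm}

Statement $\mathrm{I}(n,2)$ follows from the work of Charles, Mongardi and Pacienza~\cite{cmp} on rational curves. Statement $\mathrm{I}(n,n)$ asserts the existence of Lagrangian subvarieties, which is part of Voisin's conjectures in~\cite{voi16}. Thus those conjectures imply~\eqref{hkbound} up to a constant for all varieties of type $K3^{[n]}$.

For $n\ge3$ we do not prove the exponent $n$ unconditionally, and in general we do not compute $C$. When an explicit Lagrangian subvariety is available the method does give explicit statements. Here are two.

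\begin{prp}\label{prp:explicit}
Let $X$ be the variety of lines on a smooth cubic fourfold, or a smooth double EPW sextic. Then $\ind(\alpha)\mid\per(\alpha)^2$ for every $\alpha\in\Br(X)$ whose period is prime to $30$.
\end{prp}

We outline the proof of Theorem~\ref{thm:isotropic}. Section~\ref{sec:prelim} collects standard facts, among them a specialization lemma which allows us to assume that $X$ has Picard number $1$. Let $\alpha$ have period $\ell$. Markman's construction gives a HK variety $Y$ and a twisted vector bundle on $X\times Y$, of rank about $\ell^{2n}$, whose twist on $X$ is essentially $\alpha$. This is the source of the exponent $2n$ in~\cite{hmsyz}. The use of Mukai vectors with non-primitive first Chern class, which we also need, comes from~\cite{msyz,hmsyz}.

We make use of the second factor. The computations in Section~\ref{sec:bundle} allow us to arrange two things at once: $Y$ belongs to a finite set which does not depend on $\alpha$, and the slope of the bundle along $Y$ has denominator about $\ell$. The twist on $Y$ is nontrivial, but it vanishes on a desingularization $\wt Z$ of any isotropic subvariety $Z\subset Y$. We may therefore restrict the bundle to $X\times\wt Z$ and push it forward to $X$. In Section~\ref{sec:isotropic} we compute the rank of the result by Riemann--Roch, and find that each dimension of $Z$ removes one factor of $\ell$. Section~\ref{sec:proofs} contains the choice of the numerical data and the proofs of the results stated above.

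\section{Brauer classes and twisted sheaves}\label{sec:prelim}

\subsection{Recap}\label{subsec:recap}
Let $W$ be a smooth complex projective variety. We identify $\Br(W)$ with the torsion subgroup of the analytic cohomology group $H^2(W,\cO_W^{*})$. For $\beta\in H^2(W;\QQ)$ we let $[\beta]\in\Br(W)$ be the image of $\beta$ under the map $\exp(2\pi i\,\cdot\,)$. The class $[\beta]$ is compatible with pull-back, and it vanishes if $\beta\in H^2(W;\ZZ)+\NS(W)_{\QQ}$. We write $\Br(W)$ additively.

The index of $\alpha$ is the greatest common divisor of the ranks of the $\alpha$-twisted coherent sheaves, or equivalently of the locally free ones. Hence it divides the rank of every bounded complex of such sheaves. One has
\begin{equation}\label{indrules}
\ind(a\alpha)\mid\ind(\alpha),\qquad \ind(\alpha+\alpha')\mid\ind(\alpha)\cdot\ind(\alpha')
\end{equation}
for $a\in\ZZ$, and $\ind(\alpha)$ is the product of the indices of the primary components of $\alpha$.

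A holomorphic projective bundle $\bP\to W$ is the projectivization of a locally free sheaf twisted by the Brauer class of $\bP$. If $\bP$ is topologically the projectivization of a complex vector bundle $V$, then this Brauer class is $[c_1(V)/\rk V]$. (This fixes our sign convention.)

Let $X$ be of type $K3^{[n]}$. Then
\begin{equation}\label{lattice}
H^2(X;\ZZ)\cong U^{3}\oplus E_8(-1)^{2}\oplus\langle 2-2n\rangle,
\end{equation}
and $H^3(X;\ZZ)=0$ by~\cite{mar-int}. If $X$ is projective it follows that
\begin{equation}\label{brauer}
\Br(X)=H^2(X;\QQ)/\bigl(H^2(X;\ZZ)+\NS(X)_{\QQ}\bigr).
\end{equation}
The \emph{divisibility} of a nonzero $\lambda\in H^2(X;\ZZ)$ is the positive generator of the ideal $q_X(\lambda,H^2(X;\ZZ))$. Classes of divisibility $1$ and given square form a single orbit under the monodromy group. This follows from Eichler's criterion and Markman's description of the monodromy, see~\cite{ghs,mar-survey}.

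For a $K3$ surface $S$ we use the standard orthogonal decomposition
\begin{equation*}
H^2(S^{[n]};\ZZ)=\mu(H^2(S;\ZZ))\oplus\ZZ\delta,
\end{equation*}
where $\mu$ is an isometric embedding.

\subsection{Specialization}

\begin{lmm}\label{lmm:special}
Let $\cX\to T$ be a smooth projective family over a smooth irreducible complex variety, and let $t\in T$ be very general. For every $t_0\in T$ and every $\alpha_0\in\Br(X_{t_0})$ there exists $\alpha\in\Br(X_t)$ such that
\begin{equation*}
\per(\alpha)\mid\per(\alpha_0),\qquad \ind(\alpha_0)\mid\ind(\alpha).
\end{equation*}
\end{lmm}

\begin{proof}
The family descends to a variety $T_k$ over a countable algebraically closed field $k\subset\CC$. We take $t$ lying over the generic point of $T_k$. Let $A=\CC[[z]]$. Choose a dominant map $\Spec A\to T$ centred at $t_0$, by sending local coordinates to algebraically independent power series. Let $K$ be an algebraic closure of $\CC((z))$. The fields $K$ and $\CC$ are algebraically closed extensions of $k(T_k)$ of the same transcendence degree, hence they are isomorphic over $k(T_k)$. Thus $X_K$ and $X_t$ are isomorphic as schemes, and it suffices to find $\alpha$ on $X_K$.

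Let $\ell=\per(\alpha_0)$. By the Kummer sequence $\alpha_0$ lifts to $H^2(X_{t_0},\mu_\ell)$, which equals $H^2(X_A,\mu_\ell)$ by proper base change. Let $\alpha$ be the resulting class on $X_K$. It is killed by $\ell$. Choose an $\alpha$-twisted sheaf of rank $\ind(\alpha)$. After adjoining a root of $z$ we may assume that it is defined over $\CC((z))$. It extends to a torsion free twisted coherent sheaf on $X_A$. The extension is free at the generic point of the special fibre, so its restriction to $X_{t_0}$ is an $\alpha_0$-twisted sheaf of the same rank.
\end{proof}

\section{A projective bundle on a product of HK manifolds}\label{sec:bundle}

\subsection{Main result}

\begin{dfn}\label{dfn:adm}
Let $X$ be a HK manifold of type $K3^{[n]}$. Let $\ell\ge2$ be an integer, and let $\lambda\in H^2(X;\ZZ)$ be a class of divisibility $1$ with $q_X(\lambda)=2Q>0$. Set
\begin{equation}\label{numbers}
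e:=\gcd(\ell,Q),\qquad m:=\ell/e,\qquad r:=m\ell,\qquad s:=Q/e.
\end{equation}
The pair $(\ell,\lambda)$ is \emph{admissible} if $\gcd(\ell,s)=1$ and $\ell\nmid Q+1$.
\end{dfn}

\begin{prp}\label{prp:bundle}
Let $X$ be a projective HK variety of type $K3^{[n]}$ and let $(\ell,\lambda)$ be admissible. There exist a projective HK variety $Y$ of type $K3^{[n]}$, a Hodge isometry $\psi\colon H^2(X;\QQ)\to H^2(Y;\QQ)$, a class $\zeta\in H^2(Y;\QQ)$, and a holomorphic projective bundle $\bP\to X\times Y$ with fibres of dimension $n!r^n-1$, such that the following hold.
\begin{enumerate}
\item The Brauer class of $\bP$ is the sum of the pull-backs of classes $\alpha_X\in\Br(X)$ and $\alpha_Y\in\Br(Y)$, and $n!\bigl(\alpha_X-[\lambda/\ell]\bigr)=0$.
\item For $x\in X$, the restriction of $\bP$ to $\{x\}\times Y$ is topologically the projectivization of a complex vector bundle $V$ with
\begin{equation*}
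\ch(V)=r^n\exp(\zeta)\ch(\xi),
\end{equation*}
where $\xi$ is a class of rank $n!$ in the integral topological $K$-group of $Y$.
\item If $\gamma\in H^2(X;\ZZ)$ then $\psi(e\gamma)\in H^2(Y;\ZZ)$, and the rational number $q_Y(\psi(e\gamma),\zeta)$ has denominator exactly $m/\gcd(m,q_X(\gamma,\lambda))$.
\item If $\gamma$ and $\psi(\gamma)$ are both integral then $e$ divides $q_X(\gamma,\lambda)$.
\end{enumerate}
\end{prp}

The bundle $\bP$ is Markman's. What matters for us is Item~(3): the denominators of $\psi$ are controlled by $e$, while those of $\zeta$ are governed by $m$. We will take $e$ bounded and $m$ large.

\subsection{Vector bundles on $S^{[n]}$}
Let $S$ be a projective $K3$ surface. Let $X_n(S)$ be the isospectral Hilbert scheme, with its maps $\tau\colon X_n(S)\to S^n$ and $\rho\colon X_n(S)\to S^{[n]}$. By Haiman~\cite{haiman} the map $\rho$ is finite and flat of degree $n!$. Given vector bundles $\cE_1,\ldots,\cE_n$ on $S$, let
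\begin{equation}
\cG(\cE_1,\ldots,\cE_n):=\rho_{*}\tau^{*}(\cE_1\boxtimes\cdots\boxtimes\cE_n).
\end{equation}
These vector bundles were studied by Markman~\cite[Section~11]{mar-mod} and O'Grady~\cite[Section~2]{og-moduli}, whose notation we follow.

\begin{lmm}\label{lmm:chern}
Suppose that $\cE_1,\ldots,\cE_n$ have the same isotropic Mukai vector $(r,l,s)$. Then
\begin{equation*}
\ch\cG(\cE_1,\ldots,\cE_n)=r^n\exp(\mu(l)/r)\ch(\xi),
\end{equation*}
where $\xi\in K_0(S^{[n]})$ has rank $n!$.
\end{lmm}

\begin{proof}
The construction extends to a multilinear map $\cG\colon K_0(S)^n\to K_0(S^{[n]})$. It is the external product followed by the integral transform with kernel $\cO_{X_n(S)}$. By Grothendieck--Riemann--Roch, $\ch\cG$ is a multilinear function $G$ of the Chern characters of the arguments.

Let $\eta\in H^4(S;\ZZ)$ be the class of a point. Let $I\in K_0(S)$ be the class of the ideal sheaf of a point, so that $\ch(I)=1-\eta$, and put $\xi:=\cG(I,\ldots,I)$. If $L$ is a line bundle on $S$, then $\tau^{*}L^{\boxtimes n}$ is the pull-back by $\rho$ of the line bundle with first Chern class $\mu(c_1(L))$. The projection formula gives
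\begin{equation}\label{twist}
G\bigl(\exp(a)(1-\eta),\ldots,\exp(a)(1-\eta)\bigr)=\exp(\mu(a))\ch(\xi)
\end{equation}
for $a\in\NS(S)$. Both sides are polynomial in $a$, so~\eqref{twist} holds for $a\in\NS(S)_{\QQ}$. Since $(r,l,s)$ is isotropic it equals $r\exp(l/r)$. Therefore $\ch(\cE_i)=r\exp(l/r)(1-\eta)$, and we conclude by setting $a=l/r$.
\end{proof}

\subsection{Recap of Markman's theorem}\label{subsec:markman}
Let $S$ be a $K3$ surface with $\Pic(S)=\ZZ H$, where $H$ is ample. Let $v=(r,mH,s)$ be an isotropic Mukai vector with $r\ge2$ and $\gcd(r,s)=1$. By Mukai~\cite{mukai} the moduli space $M$ of stable sheaves with Mukai vector $v$ is a $K3$ surface, and there is a universal sheaf $\cU$ on $S\times M$. Assume that all the sheaves parametrized by $M$ are slope stable and locally free.

Let $v'=(r,l',s')$ be the Mukai vector of $\cU_{|\{x\}\times M}$. The cohomological Fourier--Mukai transform, preceded by the change of sign on $H^2(S)$, is an integral Hodge isometry $\Phi$ between the Mukai lattices of $S$ and $M$ such that
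\begin{equation}\label{swap}
\Phi(v)=(0,0,1),\qquad\Phi(0,0,1)=v'.
\end{equation}
In particular $v'$ is isotropic. By restricting $\Phi$ to the orthogonal complement of $v$ and $(0,0,1)$ one gets a Hodge isometry $\varphi\colon H^2(S;\QQ)\to H^2(M;\QQ)$, characterized by
\begin{equation}\label{defphi}
\Phi\left(0,a,\frac{a\cdot mH}{r}\right)=\left(0,\varphi(a),\frac{\varphi(a)\cdot l'}{r}\right).
\end{equation}

The following result is proved in~\cite{mar-isom}, by means of Verbitsky's theory of hyperholomorphic bundles~\cite{verb}. See also~\cite[Section~1]{msyz} and~\cite{hmsyz}, where it is applied to Mukai vectors of the above form.

\begin{thm}[Markman]\label{thm:markman}
Keep the above hypotheses. There exist a vector bundle $\cU^{[n]}$ of rank $n!r^n$ on $S^{[n]}\times M^{[n]}$, and signs in the definition of the isometry
\begin{equation*}
\varphi^{[n]}\colon H^2(S^{[n]};\QQ)\to H^2(M^{[n]};\QQ),\qquad \mu(a)+c\delta\mapsto\pm\mu(\varphi(a))\pm c\delta,
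\end{equation*}
such that the following hold.
\begin{enumerate}
\item[(a)] Let $x_1,\ldots,x_n\in S$ be distinct. Up to tensoring with a line bundle, the restriction of $\cU^{[n]}$ to the copy of $M^{[n]}$ over $\{x_1,\ldots,x_n\}$ is
\begin{equation*}
\cG(\cU_{|\{x_1\}\times M},\ldots,\cU_{|\{x_n\}\times M}).
\end{equation*}
The same holds with $S$ and $M$ exchanged.
\item[(b)] Let $X$ be a HK manifold of type $K3^{[n]}$, and let a parallel transport operator $H^2(S^{[n]};\ZZ)\to H^2(X;\ZZ)$ be given. Then $S^{[n]}\times M^{[n]}$ can be deformed, through products of HK manifolds, to a product $X\times Y$, in such a way that the deformation of the first factor induces the given operator, $\PP(\cU^{[n]})$ deforms to a holomorphic projective bundle on $X\times Y$, and $\varphi^{[n]}$ is transported to a Hodge isometry.
\end{enumerate}
\end{thm}

\subsection{Proof of Proposition~\ref{prp:bundle}}
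Choose a $K3$ surface $S$ with $\Pic(S)=\ZZ H$ and $H^2=2Q$. Since $\lambda$ has divisibility $1$, there is a parallel transport operator $H^2(S^{[n]};\ZZ)\to H^2(X;\ZZ)$ which sends $\mu(H)$ to $\lambda$. Let $v:=(r,mH,s)$, with notation as in~\eqref{numbers}. Then $v$ is isotropic because $rs=m^2Q$. Moreover $\gcd(r,s)=1$, because $r$ divides $\ell^2$.

We check that a stable sheaf with Mukai vector $v$ is slope stable and locally free. Take a slope Jordan--H\"older filtration with torsion free factors. The double duals of the factors are slope stable vector bundles. They have Mukai vectors $(a_i\ell,a_iH,b_i)$, where the $a_i$ are positive integers and
\begin{equation}\label{sums}
\sum a_i=m,\qquad\sum b_i\ge s.
\end{equation}
Equality holds on the right only if all the factors are locally free. The square of the $i$-th Mukai vector is $2a_i(a_iQ-\ell b_i)$, and it is at least $-2$. It cannot equal $-2$, since this would give $a_i=1$ and $\ell b_i=Q+1$. Hence $b_i\le a_iQ/\ell=a_is/m$. By~\eqref{sums} all these inequalities are equalities. Since $\gcd(m,s)=1$ we get $m\mid a_i$. Thus there is only one factor, and it is locally free.

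Theorem~\ref{thm:markman} now gives $Y$, $\bP$ and the transport $\psi$ of $\varphi^{[n]}$. The manifold $Y$ has a rational $(1,1)$ class of positive square, so it is projective by Huybrechts' criterion. Let $\zeta$ be the transport of $\mu(l')/r$. The deformation identifies $\bP$ topologically with $\PP(\cU^{[n]})$. Hence Item~(2) follows from Theorem~\ref{thm:markman}(a) and Lemma~\ref{lmm:chern}. For the same reason the $S^{[n]}$-component of $c_1(\cU^{[n]})/\rk\cU^{[n]}$ is congruent to
\begin{equation*}
\frac{\mu(mH)}{r}=\frac{\mu(H)}{\ell}
\end{equation*}
modulo $\frac{1}{n!}H^2(S^{[n]};\ZZ)$. As $H^2(X\times Y;\QQ)=H^2(X;\QQ)\oplus H^2(Y;\QQ)$, this proves Item~(1).

For the last two items, let $\gamma$ correspond to $\mu(a)+c\delta$, where $a\in H^2(S;\ZZ)$ and $c\in\ZZ$. Then $b:=q_X(\gamma,\lambda)$ equals $a\cdot H$. Choose $u\in\ZZ$ such that $us\equiv-b\pmod m$. The vector
\begin{equation*}
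\left(0,ea,\frac{ea\cdot mH}{r}\right)+\frac{u}{m}v=\left(u\ell,\;ea+uH,\;\frac{b+us}{m}\right)
\end{equation*}
is integral. So is its image under $\Phi$, which by~\eqref{swap} and~\eqref{defphi} is
\begin{equation*}
\left(0,\;\varphi(ea),\;\frac{\varphi(ea)\cdot l'}{r}+\frac{u}{m}\right).
\end{equation*}
Hence $\psi(e\gamma)$ is integral, and $q_Y(\psi(e\gamma),\zeta)\equiv\pm u/m$ modulo $\ZZ$. Since $\gcd(m,u)=\gcd(m,b)$, Item~(3) follows.

Finally suppose that $\psi(\gamma)$ is integral, so that $\varphi(a)$ is integral. Then
\begin{equation*}
\Phi^{-1}(0,\varphi(a),0)=(0,a,b/\ell)+yv
\end{equation*}
is an integral vector, for some $y\in\QQ$. Its middle entry shows that $my\in\ZZ$, because $H$ is primitive. Multiplying its last entry by $m$ we get that $b/e+mys\in\ZZ$. Thus $e\mid b$, which is Item~(4).\qed

\section{Twisted sheaves from isotropic subvarieties}\label{sec:isotropic}

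\subsection{Main result}
Let $(X,h)$ be a polarized HK variety of type $K3^{[n]}$ with Picard number $1$. Let $(\ell,\lambda)$ be admissible, and keep the notation of Proposition~\ref{prp:bundle}. Since $\psi$ is a Hodge isometry, $Y$ has Picard number $1$. Let $h_Y$ be the ample generator of $\NS(Y)$. Degrees of subvarieties of $Y$ are computed with respect to $h_Y$.

\begin{prp}\label{prp:rank}
Let $Z\subset Y$ be an isotropic subvariety of dimension $j\ge1$. Let $p$ be a prime such that
\begin{equation*}
w_0:=\ord_p(m)-\ord_p q_X(h,\lambda)>0.
\end{equation*}
Then
\begin{equation}\label{rankbound}
\ord_p\ind(\alpha_X)\le n\ord_p(r)-jw_0+(j+1)\ord_p(n!\deg Z).
\end{equation}
\end{prp}

\subsection{Proof of Proposition~\ref{prp:rank}}
Let $\nu\colon\wt Z\to Y$ be a projective desingularization of $Z$ followed by the inclusion. The kernel of
\begin{equation*}
\nu^{*}\colon H^2(Y;\QQ)\to H^2(\wt Z;\QQ)
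\end{equation*}
is a rational Hodge substructure whose complexification contains $H^{2,0}(Y)$. Hence it contains the transcendental part of $H^2(Y;\QQ)$, which is $h_Y^{\perp}$. This has two consequences. First, $\nu^{*}H^2(Y;\QQ)$ is contained in $\NS(\wt Z)_{\QQ}$, and so by~\eqref{brauer}
\begin{equation}\label{untwist}
\nu^{*}\alpha_Y=0.
\end{equation}
Secondly,
\begin{equation}\label{kappa}
\nu^{*}\zeta=\kappa\,\nu^{*}h_Y,\qquad\text{where }\kappa:=\frac{q_Y(h_Y,\zeta)}{q_Y(h_Y)}.
\end{equation}

By Item~(3) of Proposition~\ref{prp:bundle} the class $\psi(eh)$ is an integral multiple of $h_Y$. Thus $q_Y(\psi(eh),\zeta)$ is an integral multiple of $\kappa$. By the same item its $p$-adic valuation is $-w_0$. It follows that $\kappa\ne0$ and
\begin{equation}\label{wgeq}
w:=-\ord_p(\kappa)\ge w_0.
\end{equation}

By~\eqref{untwist} the pull-back of $\bP$ to $X\times\wt Z$ is the projectivization of a locally free sheaf $\cV$ of rank $n!r^n$ which is twisted by the pull-back of $\alpha_X$. The restriction of $\cV$ to $X\times\{z\}$ is an $\alpha_X$-twisted sheaf. The derived push-forward of $\cV$ to $X$ is a bounded complex of $\alpha_X$-twisted coherent sheaves, of rank $\chi(\wt Z,\cV_x)$, where $\cV_x$ is the (untwisted) restriction of $\cV$ to $\{x\}\times\wt Z$. Therefore
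\begin{equation}\label{tworanks}
\ind(\alpha_X)\mid n!r^n,\qquad \ind(\alpha_X)\mid\chi(\wt Z,\cV_x).
\end{equation}

Let $V$ and $\xi$ be as in Item~(2) of Proposition~\ref{prp:bundle}. The bundles $\cV_x$ and $\nu^{*}V$ have topologically isomorphic projectivizations. Hence $\cV_x$ is topologically isomorphic to $\nu^{*}V\otimes L$ for some topological line bundle $L$. By Hirzebruch--Riemann--Roch and~\eqref{kappa} we have
\begin{equation}\label{chi}
\chi(\wt Z,\cV_x)=r^nP(\kappa),\qquad
P(t):=\int_{\wt Z}\exp(t\,\nu^{*}h_Y)\ch(\nu^{*}\xi\otimes L)\Td(\wt Z).
\end{equation}
The polynomial $P$ has degree $j$ and leading coefficient $n!\deg Z/j!$. It takes integer values on $\ZZ$, by the integrality theorem of Atiyah and Hirzebruch~\cite{ah}. Hence
\begin{equation*}
j!P(t)=c_0t^j+c_1t^{j-1}+\cdots+c_j,\qquad c_i\in\ZZ,\quad c_0=n!\deg Z.
\end{equation*}
Let $a:=\ord_p(c_0)$.

Suppose that $w>a$. The term $c_0\kappa^j$ has valuation $a-jw$. Each of the remaining terms of $j!P(\kappa)$ has valuation at least $-(j-1)w$, which is strictly larger. So $P(\kappa)\ne0$, and by~\eqref{chi} and~\eqref{wgeq}
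\begin{equation*}
\ord_p\chi(\wt Z,\cV_x)\le n\ord_p(r)+a-jw\le n\ord_p(r)-jw_0+a.
\end{equation*}
Suppose that $w\le a$. Then $w_0\le a$, and
\begin{equation*}
\ord_p(n!r^n)\le n\ord_p(r)+a\le n\ord_p(r)-jw_0+(j+1)a.
\end{equation*}
In both cases~\eqref{rankbound} follows from~\eqref{tworanks}.\qed

\section{The main results}\label{sec:proofs}

\subsection{Choice of an admissible pair}
In the present subsection $(X,h)$ is a polarized HK variety of type $K3^{[n]}$ with Picard number $1$ and $q_X(h)=2d$. We let
\begin{equation}
\Lambda:=H^2(X;\ZZ),\qquad D:=12d^2(2n-2)^3.
\end{equation}
A class $x\in\Lambda$ is \emph{$p$-regular} if the linear form $q_X(x,\cdot)$ is nonzero modulo the prime $p$.

\begin{lmm}\label{lmm:lift}
Let $N\ge1$, and let $x\in\Lambda$ be $p$-regular for every prime $p\mid N$. There exists $\lambda\in x+N\Lambda$ of divisibility $1$ and positive square.
\end{lmm}

\begin{proof}
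Write $\Lambda=U\oplus\Lambda'$ and $x=au+bu'+x'$, where $u,u'$ is a standard basis of $U$ and $x'\in\Lambda'$. After adding a multiple of $N$ to $b$ we may assume that $b>0$. Let $g>0$ generate the ideal $b\ZZ+q_X(x',\Lambda')$. By hypothesis $\gcd(a,g,N)=1$. Hence there are arbitrarily large integers $a'\equiv a\pmod N$ which are prime to $g$. Take $\lambda=a'u+bu'+x'$.
\end{proof}

\begin{lmm}\label{lmm:choice}
Let $\alpha\in\Br(X)$ have period $p^k$, where $p$ is prime and $k>\ord_p(D)$. Let $p'\ne p$ be a prime which does not divide $D$, and let $\ell:=p^kp'$. There exists $\lambda\in\Lambda$ such that $(\ell,\lambda)$ is admissible and, with notation as in~\eqref{numbers}, the following hold.
\begin{enumerate}
\item $\alpha=p'\cdot[\lambda/\ell]$.
\item $p'\mid e$, $\;e\mid Dp'$, and $p'\nmid q_X(h,\lambda)$.
\item $\ord_p(r)\le2k$ and $\ord_p(m)-\ord_pq_X(h,\lambda)\ge k-\ord_p(D)$.
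\end{enumerate}
\end{lmm}

\begin{proof}
By~\eqref{brauer} we have $\alpha=[B/p^k]$ for a class $B\in\Lambda$ such that $B$ and $h$ are linearly independent modulo $p$. We are free to replace $B$ by $B+th$ with $t\in\ZZ$. Put
\begin{equation}\label{effe}
F(t):=\tfrac12q_X(B+th),\qquad\text{so that}\qquad F'(t)=q_X(h,B+th).
\end{equation}
By~\eqref{lattice} the radical of the bilinear form on $\Lambda\otimes\FF_p$ has dimension $1$ if $p\mid2n-2$, and it is zero otherwise. Hence $B+t_0h$ is $p$-regular for some $t_0\in\{0,1\}$. The class $B+th$ is then $p$-regular for every $t\equiv t_0\pmod{2n-2}$.

The polynomial $FF'$ is a cubic with leading coefficient $2d^2$. Its third finite difference with step $2n-2$ is therefore equal to $D$. It follows that for some $t\equiv t_0\pmod{2n-2}$ we have
\begin{equation}\label{valuations}
\ord_pF(t)+\ord_pF'(t)\le\ord_p(D)<k.
\end{equation}
Fix such a $t$.

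The prime $p'$ is odd, and $\Lambda\otimes\FF_{p'}$ is a nondegenerate quadratic space which is spanned by its isotropic vectors. So there is $y\in\Lambda$ with $p'\mid q_X(y)$ and $p'\nmid q_X(h,y)$. After replacing $y$ by $y+p'h$ if necessary, we have $\ord_{p'}q_X(y)=1$.

By the Chinese Remainder Theorem and Lemma~\ref{lmm:lift} there exists $\lambda\in\Lambda$, of divisibility $1$ and square $2Q>0$, such that
\begin{equation*}
\lambda\equiv B+th\pmod{p^k},\qquad\lambda\equiv y\pmod{p'^{\,2}}.
\end{equation*}
Item~(1) is clear. Since $\Lambda$ is even we have $Q\equiv F(t)$ and $q_X(h,\lambda)\equiv F'(t)$ modulo $p^k$. By~\eqref{valuations} these congruences preserve the $p$-adic valuations. Thus, letting $i:=\ord_p(Q)$, we have
\begin{equation*}
i+\ord_pq_X(h,\lambda)\le\ord_p(D)<k,\qquad \ord_{p'}(Q)=1,\qquad p'\nmid q_X(h,\lambda).
\end{equation*}
Hence $e=p^ip'$, $m=p^{k-i}$ and $r=p^{2k-i}p'$, and Items~(2) and~(3) follow. Lastly $s=Q/e$ is prime to $\ell$, and $\ell\nmid Q+1$ because $p'\mid Q$. So $(\ell,\lambda)$ is admissible.
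\end{proof}

\subsection{Proof of Theorem~\ref{thm:isotropic}}
The polarized varieties of type $K3^{[n]}$ with $q_X(h)=2d$ are the fibres of finitely many locally complete families over smooth irreducible bases, see~\cite{ghs}. A very general fibre of each family has Picard number $1$. By Lemma~\ref{lmm:special}, a constant for which~\eqref{jbound} holds on one very general fibre works for all the fibres of that family. Hence we may fix $(X,h)$ with Picard number $1$, and we may allow $C$ to depend on $X$.

We define the constant. Let $d_0$ be as in Definition~\ref{dfn:inj}. Fix two distinct primes $p_1,p_2\ge d_0$ which do not divide $D$, and let $E:=Dp_1p_2$. Let $\cY$ be the set of isomorphism classes of polarized HK varieties $(Y,h_Y)$ of type $K3^{[n]}$, with $q_Y(h_Y)\ge d_0$, for which there is a Hodge isometry $\psi\colon H^2(X;\QQ)\to H^2(Y;\QQ)$ such that $\psi(E\Lambda)\subset H^2(Y;\ZZ)$.

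The set $\cY$ is finite. Indeed $\psi^{-1}H^2(Y;\ZZ)$ lies between $E\Lambda$ and its dual lattice, so there are finitely many possibilities for the Hodge lattice $H^2(Y;\ZZ)$. By the Global Torelli Theorem each of them occurs for finitely many birational classes, because the monodromy group has finite index in the orthogonal group, see~\cite{mar-survey}. Finally, birational projective HK varieties of Picard number $1$ are isomorphic.

For each $Y\in\cY$ choose an isotropic subvariety $Z_Y\subset Y$ of dimension $j$. Let $C_0$ be the least common multiple of the indices of the elements of the finite group $\Br(X)[n!D]$, and let
\begin{equation}\label{constant}
C:=C_0\cdot D^{j}\cdot\prod_{Y\in\cY}(n!\deg Z_Y)^{j+1}.
\end{equation}

By the primary decomposition it suffices to prove that
\begin{equation}\label{goal}
\ord_p\ind(\alpha)\le(2n-j)k+\ord_p(C)
\end{equation}
whenever $p$ is a prime and $\per(\alpha)=p^k$. If $k\le\ord_p(D)$ then $\ind(\alpha)\mid C_0$, and we are done. Assume that $k>\ord_p(D)$. Choose $p'\in\{p_1,p_2\}$ different from $p$. Let $(\ell,\lambda)$ be given by Lemma~\ref{lmm:choice}, and let $Y$, $\psi$ and $\alpha_X$ be given by Proposition~\ref{prp:bundle}.

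We claim that $(Y,h_Y)\in\cY$. Since $e\mid E$, Item~(3) of Proposition~\ref{prp:bundle} gives $\psi(E\Lambda)\subset H^2(Y;\ZZ)$. Write $\psi(eh)=ah_Y$ with $a\in\ZZ$. Suppose that $p'\mid a$. Then $\gamma:=(e/p')h$ and $\psi(\gamma)$ are both integral. By Item~(4) of Proposition~\ref{prp:bundle} we get $p'\mid q_X(h,\lambda)$, which contradicts Lemma~\ref{lmm:choice}. Hence $p'\nmid a$. It follows that $p'$ divides the positive integer $q_Y(h_Y)=2de^2/a^2$, and so $q_Y(h_Y)\ge d_0$. This proves the claim.

Apply Proposition~\ref{prp:rank} to $Z_Y$. By Item~(3) of Lemma~\ref{lmm:choice} we obtain
\begin{equation}\label{almost}
\ord_p\ind(\alpha_X)\le2nk-j\bigl(k-\ord_p(D)\bigr)+(j+1)\ord_p(n!\deg Z_Y).
\end{equation}
By Item~(1) of Lemma~\ref{lmm:choice} and Item~(1) of Proposition~\ref{prp:bundle}, the class $\alpha-p'\alpha_X$ is killed by $n!$. Hence $\ind(\alpha)$ divides $C_0\ind(\alpha_X)$ by~\eqref{indrules}. Together with~\eqref{almost} and~\eqref{constant} this gives~\eqref{goal}.\qed

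\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:isotropic} it suffices to prove $\mathrm{I}(n,2)$. Fix $n$, and consider the union over all degrees of the moduli spaces of polarized HK varieties $(Y,h_Y)$ of type $K3^{[n]}$. The main theorem of~\cite{cmp} states that, outside at most finitely many connected components of this union, the linear system of some multiple of $h_Y$ contains a uniruled divisor. Choose $d_0$ larger than the value of $q_Y(h_Y)$ on each of the exceptional components.

If $q_Y(h_Y)\ge d_0$, then $Y$ contains a one-parameter family of rational curves which sweeps out an irreducible surface $Z$. A desingularization of $Z$ is uniruled, so it has no nonzero holomorphic $2$-form. Hence $Z$ is isotropic.\qed

\subsection{Proof of Proposition~\ref{prp:explicit}}
Both families are locally complete families of type $K3^{[2]}$, with $q_X(h)=6$ and $q_X(h)=2$ respectively, see~\cite{bd,og-epw}. By Lemma~\ref{lmm:special} we may assume that $X$ is very general. In the first case $X$ contains the surface of lines on a smooth hyperplane section, which is Lagrangian of degree $45$, see~\cite{voi92}. In the second case $X$ contains the fixed surface of the antisymplectic covering involution, which is Lagrangian of degree $40$, see~\cite{og-epw}. Call this surface $Z$.

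We may assume that $\alpha=[B/p^k]$ has period $p^k$, where $p\ge7$ and $k\ge1$. Let $F$ be as in~\eqref{effe}. Modulo $p$ the polynomial $F(F+1)F'$ has degree $5$, so it does not vanish at some $t\in\ZZ$. By Lemma~\ref{lmm:lift} there is $\lambda\equiv B+th\pmod{p^k}$ of divisibility $1$ and positive square. Then $(p^k,\lambda)$ is admissible, with
\begin{equation*}
e=1,\qquad m=p^k,\qquad r=p^{2k},\qquad p\nmid q_X(h,\lambda).
\end{equation*}
Since $e=1$, the isometry $\psi$ of Proposition~\ref{prp:bundle} maps $H^2(X;\ZZ)$ into $H^2(Y;\ZZ)$. It is onto because the two lattices have the same discriminant. By the Global Torelli Theorem for type $K3^{[2]}$ (see~\cite{mar-survey}) the variety $Y$ is birational to $X$. It is isomorphic to $X$ because the Picard number is $1$.

Apply Proposition~\ref{prp:rank} to $Z$. As $p\nmid2\deg Z$ we get
\begin{equation*}
\ord_p\ind(\alpha_X)\le4k-2k=2k.
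\end{equation*}
The class $\alpha-\alpha_X$ is killed by $2$, so $\alpha$ is the $p$-primary component of $\alpha_X$. Hence $\ind(\alpha)\mid p^{2k}$.\qed

\subsection{The exponent $n$ cannot be lowered}\label{subsec:lower}
This is known, see~\cite{bh}, where Hotchkiss' Hodge-theoretic method is used. We include a short argument of the same kind, to show that no constant makes up for a smaller exponent.

Let $(X,h)$ be a very general polarized variety of type $K3^{[n]}$. The lattice $h^{\perp}$ contains a hyperbolic plane, with standard basis $u,u'$. For $\ell\ge1$ the class $\alpha=[u/\ell]$ has period $\ell$. We claim that $\ell^n\mid\ind(\alpha)$.

Take a locally free $\alpha$-twisted sheaf of rank $R$. Since $H^3(X;\ZZ)=0$, its projectivization is topologically that of a complex vector bundle $V$. After tensoring $V$ with a topological line bundle we have $c_1(V)/R=u/\ell+\epsilon h$ for some $\epsilon\in\QQ$. The class $\ch(V)\exp(-c_1(V)/R)$ is a characteristic class of a holomorphic projective bundle, so it is a sum of Hodge classes. Hence the same is true of $\theta:=\ch(V)\exp(-u/\ell)\Td(X)$. Let
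\begin{equation*}
f(a,b):=\int_X\theta\cdot\exp(au+bu').
\end{equation*}
The Hodge group of $H^{*}(X;\QQ)$ acts by ring automorphisms, fixes $\theta$, and surjects onto $\mathrm{SO}(h^{\perp})$. Therefore $f(ta,b/t)=f(a,b)$ for all $t\ne0$. So $f$ is a polynomial in $ab$, of degree at most $n$. Fujiki's formula gives $\int_Xu^nu'^{\,n}=n!$, and thus the coefficient of $(ab)^n$ is $R/n!$.

For $b\in\ZZ$ the number $f(1/\ell,b)=\int_X\ch(V)\exp(bu')\Td(X)$ is an integer by~\cite{ah}. Its $n$-th finite difference with respect to $b$ is $R/\ell^n$. Hence $\ell^n\mid R$, which proves the claim.

\end{document}
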